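\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\CC}{\mathscr C_\infty}
\newcommand{\FF}{\mathscr F}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\pc}{p_{\mathrm c}}
\DeclareMathOperator{\Div}{div}

\title[A short proof of the functional CLT]
{A short proof of the functional CLT for random walk among
bounded random conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Biskup and Prescott, and independently Mathieu, showed that the random walk
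on $\Z^d$, $d\ge2$, among supercritical i.i.d.\ conductances in $[0,1]$
scales to a non-degenerate, isotropic Brownian motion in almost every
environment. We give a short proof that uses no heat-kernel bounds, no
isoperimetric or Sobolev inequalities and no spatial estimates on the
corrector. These are replaced by one maximal inequality, valid for almost
every starting point of any ergodic reversible Markov chain, which we derive
from a quadratic minimization problem and elementary martingale bounds.
Beyond uniqueness of the infinite cluster, percolation theory is needed only
to see that the diffusion constant is positive.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

Attach to each nearest-neighbor edge $b$ of $\Z^d$ a \emph{conductance}
$\omega_b\in[0,1]$, independently and with a common distribution. We write
$\Omega$ for the space of such environments, $\PP$ for their law and $\E$ for
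the expectation. Our standing assumption is
\begin{equation}
\label{super}
\PP(\omega_b>0)>\pc(d),
\end{equation}
with $\pc(d)$ the critical probability of bond percolation. The edges of
positive conductance then a.s.\ form exactly one infinite cluster $\CC$;
see \cite[Theorem~8.1]{Grimmett}. Given $\omega\in\Omega$, let $P_\omega$ be
the law of the Markov chain $X=(X_n)$ that starts at $X_0=0$, moves according
to
\begin{equation}
P_\omega(X_{n+1}=y\mid X_n=x):=\frac{\omega_{xy}}{2d},\qquad |x-y|=1,
\end{equation}
and stays put with the remaining probability. We are interested in the
\emph{quenched} scaling limit of $X$, that is, the limit under $P_\omega$ for
a fixed typical $\omega$ with $0\in\CC$.

The usual first step is to write $X$ as a martingale plus a remainder, the
\emph{corrector}. The martingale obeys a quenched functional CLT for soft
reasons, so the task is to show that the remainder stays $o(\sqrt n)$ during
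the first $n$ steps. On $\Z$, with $\E(1/\omega_b)<\infty$, this is easy. The
martingale is $\varphi_\omega(X_n)$, where $\varphi_\omega$ increases by
$\omega_b^{-1}/\E(\omega_b^{-1})$ across the edge $b$, and the law of large
numbers gives $\varphi_\omega(x)-x=o(|x|)$.

In $d\ge2$, the theory of Kipnis and Varadhan~\cite{KV} and De Masi, Ferrari,
Goldstein and Wick~\cite{DFGW} controls the remainder after averaging
over~$\omega$. Quenched results have required geometric input. Sidoravicius
and Sznitman~\cite{SS} treated uniformly elliptic conductances, as well as
percolation clusters in $d\ge4$. Berger and Biskup~\cite{BB} and Mathieu and
Piatnitski~\cite{MP} covered the clusters in all $d\ge2$, drawing on Barlow's
estimates~\cite{Barlow}. Under \eqref{super} alone, Gaussian heat-kernel
bounds can fail~\cite{BBHK}. Biskup and Prescott~\cite{BP} and
Mathieu~\cite{Mathieu}, who settled this case, therefore watch the walk only
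on a cluster of edges with conductances bounded below. They estimate the holes
of that cluster and the distances in it by renormalization, and they use
isoperimetry to bound the heat kernel of the induced walk. In~\cite{BP} this
is combined with Nash's entropy method to prove that the corrector is
sublinear in space. A similar reduction underlies the extension to unbounded
conductances by Andres, Barlow, Deuschel and Hambly~\cite{ABDH}. Later proofs
by Moser iteration~\cite{ADS,BS,DNS} avoid heat kernels, but they need Sobolev
inequalities and negative moments of the nonzero conductances.

One may ask whether geometry is needed at all to pass from the averaged to the
quenched statement. We show that it is not: reversibility and ergodicity
suffice. The resulting proof treats all dimensions and all conductance laws in
the same way.

\smallskip\noindent
\emph{Note}: The works closest to ours in method are those of Derriennic and
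Lin~\cite{DL} and Cuny and Peligrad~\cite{CP}. They prove quenched CLTs for
abstract reversible chains under a strengthened form of the spectral condition
of~\cite{KV}; in~\cite{CP} the extra factor is the square of an iterated
logarithm. Our argument needs no such factor, and so no quantitative
information about the environment. Several of its tools are borrowed:
approximation by resolvents comes from~\cite{KV}, its use along dyadic scales
appears in Maxwell and Woodroofe~\cite{MW}, and the forward-backward
martingale decomposition is due to Lyons and Zheng~\cite{LZ}. What we believe
to be new is Theorem~\ref{thm-max}, and the way a weighted resolvent and an
energy identity along the path are combined to prove it.

\section{Main results and outline}
\label{sec-main}

Set $\PP_0:=\PP(\,\cdot\mid 0\in\CC)$, with expectation $\E_0$, and let
$C[0,T]$ be the space of continuous paths $[0,T]\to\R^d$ with the supremum
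norm. Our goal is the following statement, which is Theorem~2.1 of~\cite{BP}.

\begin{theorem}
\label{thm-main}
Let $d\ge2$, assume \eqref{super} and put
\begin{equation}
\label{Bn}
B_n(t):=\frac1{\sqrt n}\Bigl(X_{\lfloor tn\rfloor}
+(tn-\lfloor tn\rfloor)(X_{\lfloor tn\rfloor+1}-X_{\lfloor tn\rfloor})\Bigr).
\end{equation}
There is a non-random $\sigma^2\in(0,\infty)$ such that, for
$\PP_0$-a.e.~$\omega$ and every $T>0$, the law of $B_n$ under $P_\omega$
converges weakly on $C[0,T]$ to that of a Brownian motion with covariance
matrix $\sigma^2 I$.
\end{theorem}

The proof rests on an inequality for general Markov chains. Let $\Pi$ be a
Markov kernel on a probability space $(\Omega,\FF,\mu)$. Write $P_\omega$ and
$E_\omega$ for the law and expectation of the chain $(\eta_j)_{j\ge0}$ started
at $\omega$, and $\sP$ and $\sE$ for those of the chain started from $\mu$.
(In our application, $\mu=\PP_0$ and $\eta_j$ is the environment seen
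from~$X_j$.) The chain is \emph{reversible} if $(\eta_0,\eta_1)$ and
$(\eta_1,\eta_0)$ have the same law under $\sP$. It is \emph{ergodic} if every
bounded $f$ with $\Pi f=f$ $\mu$-a.s.\ is $\mu$-a.s.\ constant. All functions
are assumed measurable.

For $F\colon\Omega\times\Omega\to\R$ define
\begin{equation}
S_n(F):=\sum_{j=0}^{n-1}F(\eta_j,\eta_{j+1})
\quad\text{and}\quad
S_n^\star(F):=\max_{k\le n}|S_k(F)|.
\end{equation}
A \emph{flow} is a function $G\colon\Omega\times\Omega\to\R$ such that
\begin{equation}
G(\omega,\omega')=-G(\omega',\omega)
\quad\text{and}\quad
\|G\|^2:=\sE\,G(\eta_0,\eta_1)^2<\infty.
\end{equation}

\begin{theorem}
\label{thm-max}
Let $G$ be a flow for a reversible, ergodic chain. Then for $\mu$-a.e.\
$\omega$ and all $\lambda>0$,
\begin{equation}
\limsup_{n\to\infty}P_\omega\bigl(S_n^\star(G)>\lambda\sqrt n\,\bigr)
\le\frac{3\|G\|}{\lambda}.
\end{equation}
\end{theorem}

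To see why this is relevant, note that for a reversible chain the flows,
modulo null sets, form a Hilbert space. We denote its inner product by
$(\cdot,\cdot)$. For $f\in L^2(\mu)$ and a flow $G$, let
\begin{equation}
\nabla f(\omega,\omega'):=f(\omega')-f(\omega)
\quad\text{and}\quad
\Div G(\omega):=E_\omega G(\eta_0,\eta_1).
\end{equation}
Then $\nabla f$ is a flow, and exchanging $\eta_0$ with $\eta_1$ shows that
\begin{equation}
\label{parts}
(G,\nabla f)=-2\int f\Div G\,\dd\mu .
\end{equation}
Let $L^2_\nabla$ be the closure of $\{\nabla f\colon f\text{ bounded}\}$. Each
coordinate of the corrector along the path has the form $S_n(G)$ with
$G\in L^2_\nabla$. The sum $S_n(\nabla f)$ telescopes, so it is bounded when
$f$ is, and Theorem~\ref{thm-max} takes care of the small flow $G-\nabla f$.
We thus control the corrector only where the walk goes. Its sublinearity in
all of space, an intermediate result of~\cite{BP}, is neither used nor
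reproved.

Besides uniqueness of $\CC$, we quote three textbook facts.

\smallskip\noindent
\textbf{(E)} \emph{Ergodic theorems of Birkhoff and Hopf}
\cite[Chapter~1]{Krengel}. For an ergodic chain with stationary law $\mu$, any
$h\in L^1(\mu)$ and $\mu$-a.e.~$\omega$, the averages
$\frac1n\sum_{j<n}h(\eta_j)$ tend to $\int h\,\dd\mu$, $P_\omega$-a.s., and so
do their $P_\omega$-expectations.

\smallskip\noindent
\textbf{(M)} \emph{Martingale functional CLT} \cite[Theorem~VIII.3.33]{JS}.
Let $(M_n,\FF_n)$ be a square-integrable martingale in $\R^d$ with $M_0=0$ and
increments $\Delta_j:=M_{j+1}-M_j$. Suppose that, for a non-random matrix $D$
and every $\delta>0$, a.s.,
\begin{equation}
\label{LF}
\frac1n\sum_{j<n}E\bigl(\Delta_j\Delta_j^{\mathsf T}\bigm|\FF_j\bigr)\to D,
\qquad
\frac1n\sum_{j<n}E\bigl(|\Delta_j|^2\one_{\{|\Delta_j|>\delta\sqrt n\}}
\bigm|\FF_j\bigr)\to0.
\end{equation}
Then $M$, scaled and interpolated as in \eqref{Bn}, converges weakly on every
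$C[0,T]$ to a Brownian motion with covariance matrix $D$.

\smallskip\noindent
\textbf{(P)} \emph{Disjoint crossings} \cite[Theorem~7.68; for $d=2$ see also
Lemma~11.22]{Grimmett}. For bond percolation with $d\ge2$ and $p>\pc(d)$, let
$N_r$ be the maximal number of edge-disjoint open paths in
$\Lambda_r:=[-r,r]^d\cap\Z^d$ that join the faces $\{x_1=-r\}$ and
$\{x_1=r\}$. There is $\beta>0$ such that the mean of $N_r$ is at least
$\beta r^{d-1}$ for all large $r$.

\smallskip
In Sect.~\ref{sec-perc} we turn (P), which is used nowhere else, into the
bound that will give $\sigma^2>0$. Sect.~\ref{sec-corr} constructs the
corrector, and Sect.~\ref{sec-conv} deduces Theorem~\ref{thm-main} from
Theorem~\ref{thm-max}. These steps follow classical lines and are included for
completeness. Theorem~\ref{thm-max} is proved in Sect.~\ref{sec-max}, which
does not depend on Sects.~\ref{sec-perc}--\ref{sec-conv}.

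\section{Percolation estimate}
\label{sec-perc}

Let $e_1,\dots,e_d$ be the coordinate vectors and let
$(\tau_z\omega)_{xy}:=\omega_{x+z,y+z}$. The next lemma says that the step of
the walk cannot be approximated by gradients. Bounding conductivity from below
by disjoint crossings is a well-known device; see Chayes and Chayes~\cite{CC}
and, for diffusion constants, \cite{DFGW} and Faggionato~\cite{Faggionato}.

\begin{lemma}
\label{lem-perc}
Let $d\ge2$ and assume \eqref{super}. There is $c>0$ such that, for all
bounded $f\colon\Omega\to\R$,
\begin{equation}
\E_0E_\omega\bigl|e_1\cdot X_1-f(\tau_{X_1}\omega)+f(\omega)\bigr|\ge c.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\alpha>0$ with $\PP(\omega_b\ge\alpha)>\pc(d)$ and apply (P) to the
edges with $\omega_b\ge\alpha$. Let $g(\omega)$ be the inner expectation
above; it is defined and bounded on all of $\Omega$. With
$\psi(x):=x_1-f(\tau_x\omega)$ we have
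\[
g(\tau_x\omega)=\frac1{2d}\sum_{y\colon|y-x|=1}\omega_{xy}\,|\psi(y)-\psi(x)|.
\]
Let $A_r$ be the event that the origin is joined to at least $r$ sites by
edges of positive conductance. Along each of the $N_r$ crossings, $\psi$
increases by at least $2r-2\sup|f|$, and each site $x$ on a crossing satisfies
$\tau_x\omega\in A_r$. Since the crossings share no edges,
\[
N_r\bigl(2r-2\sup|f|\bigr)
\le\frac{2d}\alpha\sum_{x\in\Lambda_r}(g\one_{A_r})(\tau_x\omega).
\]
Take the $\PP$-expectation, divide by $r^d$ and let $r\to\infty$. The events
$A_r$ decrease to $\{0\in\CC\}$, so
\[
2\beta\le\frac{2d}\alpha\,2^d\,\E\bigl(g\one_{\{0\in\CC\}}\bigr)
\le\frac{2d}\alpha\,2^d\,\E_0g.
\]
This is the claim with $c:=\alpha\beta/(d2^d)$.
\end{proof}

\section{Corrector}
\label{sec-corr}

Under $P_\omega$, the sequence $\eta_j:=\tau_{X_j}\omega$ is a Markov chain on
$\Omega$ with kernel $\Pi f(\omega)=E_\omega f(\tau_{X_1}\omega)$. We use the
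notation of Sect.~\ref{sec-main} for this chain, with $\mu:=\PP_0$ and with
$\sP$ standing for the joint law of $\omega$ and $X$. The content of this
section goes back to \cite{KV,DFGW}; for the construction by projection see
also \cite{MP,BP}.

\begin{lemma}
\label{lem-env}
Under $\sP$, the triples $(\eta_0,\eta_1,X_1)$ and $(\eta_1,\eta_0,-X_1)$ have
the same law. The chain $(\eta_j)$ is reversible and ergodic.
\end{lemma}

\begin{proof}
The triples coincide when $X_1=0$. For $|z|=1$ we have
$\omega_{0z}\one_{\{0\in\CC\}}=\omega_{0z}\one_{\{z\in\CC\}}$. Replacing
$\omega$ by $\tau_{-z}\omega$ therefore gives, for any bounded $F$,
\[
\E\bigl[\omega_{0z}\one_{\{0\in\CC\}}F(\omega,\tau_z\omega,z)\bigr]
=\E\bigl[\omega_{0,-z}\one_{\{0\in\CC\}}F(\tau_{-z}\omega,\omega,z)\bigr].
\]
Summing over $z$ proves the first claim, and with it reversibility.

If $f$ is bounded and $\Pi f=f$ $\PP_0$-a.s., then $\Div\nabla f=0$, and so
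$\|\nabla f\|=0$ by \eqref{parts}. By translation invariance it follows that,
$\PP$-a.s., $f(\tau_x\omega)=f(\tau_y\omega)$ whenever $x\in\CC$ and
$\omega_{xy}>0$. As $\CC$ is connected, $x\mapsto f(\tau_x\omega)$ takes a
single value on $\CC$. This value is a shift-invariant function of $\omega$,
and hence is $\PP$-a.s.\ constant.
\end{proof}

\begin{proposition}
\label{prop-corr}
There are $G_1,\dots,G_d\in L^2_\nabla$ such that
\begin{equation}
\label{decomp}
M_n:=X_n-\bigl(S_n(G_1),\dots,S_n(G_d)\bigr)
\end{equation}
has the following properties:
\begin{enumerate}
\item[(1)] (Zero drift) $E_\omega M_1=0$ for $\PP_0$-a.e.~$\omega$.
\item[(2)] (Covariance) The matrix $D:=\sE(M_1M_1^{\mathsf T})$ equals
$\sigma^2I$ with $0<\sigma^2\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The variables $G(\eta_0,\eta_1)$ with $G\in L^2_\nabla$ form a closed subspace
of $L^2(\sP)$. Let $G_i(\eta_0,\eta_1)$ be the orthogonal projection of
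$e_i\cdot X_1$ onto it. The symmetry in Lemma~\ref{lem-env} changes the sign
of $M_1$, so for all bounded $f$,
\[
0=\sE\bigl[M_1\bigl(f(\eta_1)-f(\eta_0)\bigr)\bigr]
=-2\,\sE\bigl[M_1f(\eta_0)\bigr].
\]
This proves (1). By linearity of the projection,
\begin{equation}
\label{var}
v\cdot Dv=\inf_{f\text{ bounded}}
\sE\bigl[\bigl(v\cdot X_1-f(\eta_1)+f(\eta_0)\bigr)^2\bigr],
\qquad v\in\R^d.
\end{equation}
Permutations and reflections of the coordinates, applied to both $\omega$ and
$X$, preserve $\sP$. They thus preserve the quadratic form \eqref{var}, which
forces $D=\sigma^2I$. The choice $f=0$ gives $\sigma^2\le1$, while
Lemma~\ref{lem-perc} and the Cauchy--Schwarz inequality give $\sigma^2\ge c^2$.
\end{proof}

\section{Convergence to Brownian motion}
\label{sec-conv}

In this section we take Theorem~\ref{thm-max} for granted. As is customary
with maximal inequalities, we use it to extend a limit statement from a dense
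set to its closure.

\begin{lemma}
\label{lem-small}
Consider a reversible, ergodic chain and let $G\in L^2_\nabla$. Then
$S_n^\star(G)/\sqrt n\to0$ in $P_\omega$-probability, for $\mu$-a.e.~$\omega$.
\end{lemma}

\begin{proof}
Pick bounded $f_k$ with $\|G-\nabla f_k\|\to0$. Since
$S_n^\star(G)\le S_n^\star(G-\nabla f_k)+2\sup|f_k|$,
Theorem~\ref{thm-max} shows that for $\mu$-a.e.~$\omega$, all $k$ and all
$\lambda>0$,
\[
\limsup_{n\to\infty}P_\omega\bigl(S_n^\star(G)>2\lambda\sqrt n\,\bigr)
\le\frac{3\|G-\nabla f_k\|}\lambda.
\]
Now let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $M$ be as in \eqref{decomp}. Given $X_0,\dots,X_j$, the increment
$M_{j+1}-M_j$ is distributed as $M_1$ under $P_{\eta_j}$. Since $\PP_0$ is
stationary for $(\eta_j)$, Proposition~\ref{prop-corr} shows that $M$ is a
square-integrable $P_\omega$-martingale for $\PP_0$-a.e.~$\omega$.

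Applying (E) to the entries of $\omega\mapsto E_\omega(M_1M_1^{\mathsf T})$
gives the first condition in \eqref{LF}, with $D=\sigma^2I$. Applying it to
$\omega\mapsto E_\omega(|M_1|^2\one_{\{|M_1|>K\}})$ bounds the upper limit of
the second expression in \eqref{LF} by $\sE(|M_1|^2\one_{\{|M_1|>K\}})$ for
every integer $K$, and this tends to zero as $K\to\infty$. By (M), the scaled
and interpolated path of $M$ has the asserted limit for $\PP_0$-a.e.~$\omega$.
Its distance from $B_n$ in $C[0,T]$ is at most
\[
\frac1{\sqrt n}\sum_{i=1}^dS^\star_{\lceil Tn\rceil}(G_i),
\]
which tends to zero in $P_\omega$-probability by Lemmas~\ref{lem-env}
and~\ref{lem-small}. Hence $B_n$ has the same limit.
\end{proof}

The next two remarks record by-products of the argument.

\begin{remark}
Kipnis and Varadhan \cite[Remark~1.7]{KV} asked whether their functional CLT
for $\sum_{j<n}h(\eta_j)$ holds from almost every starting point; see
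also~\cite{DL,CP}. Lemma~\ref{lem-small} shows that it does. Their hypothesis
is that $h\in L^2(\mu)$ and $|\int hf\,\dd\mu|\le C\|\nabla f\|$ for all
bounded $f$. The Riesz representation theorem and \eqref{parts} then yield
$G\in L^2_\nabla$ with $\Div G=h$. So $\sum_{j<n}h(\eta_j)-S_n(G)$ is a
martingale, to which (E) and (M) apply as above.
\end{remark}

\begin{remark}
Let the conductances instead be positive, stationary and ergodic, with
$\E\omega_b<\infty$ and $\E(1/\omega_b)<\infty$ for all $b$. Let the walk jump
from $x$ to $y$ with probability $\omega_{xy}/\pi_\omega(x)$, where
$\pi_\omega(x):=\sum_z\omega_{xz}$, and take $\mu(\dd\omega)$ proportional to
$\pi_\omega(0)\PP(\dd\omega)$. The same proof gives a quenched functional CLT
with covariance \eqref{var}. This is non-degenerate because
$v_i-f\circ\tau_{e_i}+f$ has mean $v_i$, and so
\[
v_i^2\le\E(1/\omega_{0,e_i})\,
\E\bigl[\omega_{0,e_i}(v_i-f\circ\tau_{e_i}+f)^2\bigr].
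\]
This result is known in $d\le2$ (see Biskup~\cite{Biskup}), whereas in $d\ge3$
the theorems of \cite{ADS,BS} require higher moments.
\end{remark}

\section{Maximal inequality}
\label{sec-max}

It remains to prove Theorem~\ref{thm-max}. Throughout, $(\eta_j)$ is an
arbitrary reversible, ergodic chain. We begin with the averaged version of the
inequality, which is a standard consequence of the Lyons--Zheng
decomposition~\cite{LZ}; see also Wu~\cite{Wu}.

\begin{lemma}
\label{lem-LZ}
For every flow $J$ and all $n\ge1$ we have
$\sE\,[S_n^\star(J)^2]\le16\,n\|J\|^2$.
\end{lemma}

\begin{proof}
Put $g:=\Div J$, so that $\int g^2\,\dd\mu\le\|J\|^2$, and let
\[
\xi_j:=J(\eta_j,\eta_{j+1})-g(\eta_j),\qquad
\hat\xi_j:=J(\eta_{j+1},\eta_j)-g(\eta_{j+1}).
\]
By antisymmetry of $J$, for $1\le k\le n$,
\[
2S_k(J)=\sum_{j<k}\xi_j+\sum_{k\le j<n}\hat\xi_j-\sum_{j<n}\hat\xi_j
+g(\eta_0)-g(\eta_k).
\]
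Under $\sP$ the $\xi_j$ are martingale differences with
$\sE\,\xi_j^2\le\|J\|^2$. By reversibility, $(\hat\xi_{n-1},\dots,\hat\xi_0)$
has the same law as $(\xi_0,\dots,\xi_{n-1})$. Now maximize the absolute value
of each of the five terms over $k$ and take $L^2(\sP)$-norms. Doob's
inequality bounds each of the first two by $2\sqrt n\,\|J\|$. Each of the
other three is at most $\sqrt n\,\|J\|$; for the last one use
$\max_kg(\eta_k)^2\le\sum_{k=1}^ng(\eta_k)^2$. So $S_n^\star(J)$ has norm at
most $\frac72\sqrt n\,\|J\|$.
\end{proof}

An averaged bound yields an almost-sure one as soon as it is summable over
dyadic~$n$. We will split $G$ into a gradient and a nearly divergence-free
flow in such a way that all error terms have this property. Fix a flow $G$ and
introduce the weight
\begin{equation}
W(\omega):=1+E_\omega\bigl[G(\eta_0,\eta_1)^2\bigr],
\end{equation}
which lies in $L^1(\mu)$.

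\begin{lemma}
\label{lem-approx}
There are functions $u_n\in L^2(W\dd\mu)$, $n\ge1$, such that the flows
$R_n:=G-\nabla u_n$ satisfy
\begin{equation}
\label{EL}
\Div R_n=-\frac1{2n}Wu_n\qquad\mu\text{-a.s.}
\end{equation}
and the numbers $\epsilon_n:=\frac1n\int Wu_n^2\,\dd\mu$ satisfy
\begin{equation}
\label{summable}
\sum_{k\ge0}\epsilon_{2^k}\le2\|G\|^2.
\end{equation}
\end{lemma}

\begin{proof}
On the Hilbert space $L^2(W\dd\mu)$ consider
\[
\mathcal E_n(u):=\|G-\nabla u\|^2+\frac1n\int Wu^2\,\dd\mu.
\]
Since $\|\nabla u\|^2\le4\int Wu^2\,\dd\mu$, the quadratic part of
$\mathcal E_n$ is the square of an equivalent Hilbert norm. Hence
$\mathcal E_n$ has a minimizer $u_n$, and
\[
(R_n,\nabla f)=\frac1n\int Wu_nf\,\dd\mu,\qquad f\in L^2(W\dd\mu).
\]
This applies to all bounded $f$, so \eqref{parts} gives \eqref{EL}. Next,
\[
\min\mathcal E_n-\min\mathcal E_{2n}
\ge\mathcal E_n(u_n)-\mathcal E_{2n}(u_n)=\tfrac12\epsilon_n.
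\]
The left-hand side telescopes over $n=2^k$, and
$0\le\min\mathcal E_n\le\mathcal E_n(0)=\|G\|^2$. This proves
\eqref{summable}.
\end{proof}

The weight $W$ was chosen so that the antisymmetric function
\begin{equation}
J_n(\omega,\omega'):=\bigl(u_n(\omega)+u_n(\omega')\bigr)G(\omega,\omega')
\end{equation}
is a flow. Indeed, by reversibility,
\begin{equation}
\label{Jnorm}
\|J_n\|^2\le4\,\sE\bigl[u_n(\eta_0)^2G(\eta_0,\eta_1)^2\bigr]\le4n\epsilon_n.
\end{equation}
Our estimates will involve a main term $V_n(\omega):=E_\omega S_n(G^2)$ and an
error term
\begin{equation}
\label{rho}
\rho_n(\omega):=E_\omega S_n^\star(J_n)
+E_\omega\Bigl[u_n(\eta_0)^2+u_n(\eta_n)^2
+\frac1n\sum_{j<n}(Wu_n^2)(\eta_j)\Bigr].
\end{equation}

\begin{lemma}
\label{lem-error}
For $\mu$-a.e.~$\omega$ we have $V_n/n\to\|G\|^2$ and $\rho_n/n\to0$ as
$n\to\infty$ along powers of two.
\end{lemma}

\begin{proof}
The first limit is (E) for $h=W-1$. Let $a_n$ and $b_n$ be the two
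expectations in \eqref{rho}. Jensen's inequality, Lemma~\ref{lem-LZ} and
\eqref{Jnorm} give $\int(a_n/n)^2\,\dd\mu\le64\epsilon_n$. Stationarity and
$W\ge1$ give $\int(b_n/n)\,\dd\mu\le3\epsilon_n$. By \eqref{summable}, the sum
of $(a_n/n)^2+b_n/n$ over $n=2^k$ is integrable, so its terms tend to zero
$\mu$-a.s.
\end{proof}

We now come to the central step, a version along the path of Caccioppoli's
energy estimate. It consists of one identity, read in two directions.

\begin{lemma}
\label{lem-energy}
For $\mu$-a.e.~$\omega$, all $n\ge1$ and all stopping times $\nu\le n$,
\begin{equation}
\label{energy}
E_\omega S_n(R_n^2)\le V_n+2\rho_n
\quad\text{and}\quad
E_\omega\bigl[u_n(\eta_\nu)^2\bigr]\le\tfrac12V_n+2\rho_n.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $n$ from $u_n$, $R_n$ and $J_n$. At a point
$(\omega,\omega')$ write $u$ and $u'$ for $u(\omega)$ and $u(\omega')$. From
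$G=R+(u'-u)$ we get
\[
G^2=R^2+(\nabla u)^2+2(u'-u)R
\quad\text{and}\quad
J=(u+u')R+\nabla(u^2),
\]
and therefore
\begin{equation}
\label{pointwise}
R^2+(\nabla u)^2=G^2+2\nabla(u^2)-2J+4uR.
\end{equation}
Evaluate this at $(\eta_j,\eta_{j+1})$. Every term is $\sP$-integrable, and
\eqref{EL} holds $\sP$-a.s.\ at $\eta_j$. For $\omega$ outside a single
$\mu$-null set, the same is then true under $P_\omega$ for all $j$ and $n$. In
particular, given $\eta_0,\dots,\eta_j$, the last term in \eqref{pointwise}
has conditional mean $-\frac2n(Wu^2)(\eta_j)$. These variables also determine
the event $\{j<\nu\}$, so summing over $j<\nu$ yields
\begin{multline}
\label{identity}
E_\omega S_\nu\bigl(R^2+(\nabla u)^2\bigr)
=E_\omega S_\nu(G^2)+2E_\omega\bigl[u(\eta_\nu)^2\bigr]\\
-2E_\omega\Bigl[u(\eta_0)^2+S_\nu(J)
+\frac1n\sum_{j<\nu}(Wu^2)(\eta_j)\Bigr].
\end{multline}
For $\nu=n$ the right-hand side is at most $V_n+2\rho_n$, which proves the
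first bound. The summands on the left are nonnegative, so the left-hand side
is at most $V_n+2\rho_n$ for every $\nu\le n$. The last expectation in
\eqref{identity} is at most $\rho_n$, and $S_\nu(G^2)\ge0$. Hence
$2E_\omega[u(\eta_\nu)^2]\le V_n+4\rho_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-max}]
For $\mu$-a.e.~$\omega$ and every $n$, the process
\[
Y_k:=\sum_{j<k}\bigl[R_n(\eta_j,\eta_{j+1})-\Div R_n(\eta_j)\bigr],
\qquad k\le n,
\]
is a $P_\omega$-martingale, and
$E_\omega Y_\nu^2\le E_\omega Y_n^2\le E_\omega S_n(R_n^2)$ for all stopping
times $\nu\le n$. By $G=\nabla u_n+R_n$ and \eqref{EL},
\[
S_\nu(G)=Y_\nu+u_n(\eta_\nu)-u_n(\eta_0)
-\frac1{2n}\sum_{j<\nu}(Wu_n)(\eta_j).
\]
Apply the Cauchy--Schwarz inequality to each term. Using \eqref{energy} for
the first two, and $\frac1n\sum_{j<n}E_\omega W(\eta_j)=1+V_n/n$ for the last,
we obtain $E_\omega|S_\nu(G)|\le K_n$, where
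\[
K_n:=\sqrt{V_n+2\rho_n}+\sqrt{\tfrac12V_n+2\rho_n}+\sqrt{\rho_n}
+\tfrac12\sqrt{(1+V_n/n)\rho_n}
\]
does not depend on $\nu$. By Lemma~\ref{lem-error},
$K_n/\sqrt n\to(1+2^{-1/2})\|G\|$ along powers of two, $\mu$-a.s.

Given $m\ge1$ and $\lambda>0$, let $n$ be the power of two with $m\le n<2m$.
Let $\nu$ be the first $k\le m$ with $|S_k(G)|>\lambda\sqrt m$, and set
$\nu:=m$ if there is none. Markov's inequality gives
\[
P_\omega\bigl(S_m^\star(G)>\lambda\sqrt m\,\bigr)
\le\frac{E_\omega|S_\nu(G)|}{\lambda\sqrt m}
\le\frac{\sqrt2}{\lambda}\,\frac{K_n}{\sqrt n}.
\]
As $m\to\infty$, the right-hand side tends to
$(1+\sqrt2)\|G\|/\lambda\le3\|G\|/\lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDH}
S.~Andres, M.T.~Barlow, J.-D.~Deuschel and B.M.~Hambly (2013).
Invariance principle for the random conductance model.
\textit{Probab. Theory Related Fields} \textbf{156}, 535--580.

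\bibitem{ADS}
S.~Andres, J.-D.~Deuschel and M.~Slowik (2015).
Invariance principle for the random conductance model in a degenerate ergodic
environment. \textit{Ann. Probab.} \textbf{43}, 1866--1891.

\bibitem{Barlow}
M.T.~Barlow (2004). Random walks on supercritical percolation clusters.
\textit{Ann. Probab.} \textbf{32}, 3024--3084.

\bibitem{BS}
P.~Bella and M.~Sch\"affner (2020).
Quenched invariance principle for random walks among random degenerate
conductances. \textit{Ann. Probab.} \textbf{48}, 296--316.

\bibitem{BB}
N.~Berger and M.~Biskup (2007).
Quenched invariance principle for simple random walk on percolation clusters.
\textit{Probab. Theory Related Fields} \textbf{137}, 83--120.

\bibitem{BBHK}
N.~Berger, M.~Biskup, C.E.~Hoffman and G.~Kozma (2008).
Anomalous heat-kernel decay for random walk among bounded random conductances.
\textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{44}, 374--392.

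\bibitem{Biskup}
M.~Biskup (2011). Recent progress on the random conductance model.
\textit{Probab. Surveys} \textbf{8}, 294--373.

\bibitem{BP}
M.~Biskup and T.M.~Prescott (2007).
Functional CLT for random walk among bounded random conductances.
\textit{Electron. J. Probab.} \textbf{12}, 1323--1348.

\bibitem{CC}
J.T.~Chayes and L.~Chayes (1986).
Bulk transport properties and exponent inequalities for random resistor and
flow networks. \textit{Commun. Math. Phys.} \textbf{105}, 133--152.

\bibitem{CP}
C.~Cuny and M.~Peligrad (2012).
Central limit theorem started at a point for stationary processes and additive
functionals of reversible Markov chains.
\textit{J. Theoret. Probab.} \textbf{25}, 171--188.

\bibitem{DFGW}
A.~De Masi, P.A.~Ferrari, S.~Goldstein and W.D.~Wick (1989).
An invariance principle for reversible Markov processes. Applications to
random motions in random environments.
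\textit{J. Statist. Phys.} \textbf{55}, 787--855.

\bibitem{DL}
Y.~Derriennic and M.~Lin (2001).
The central limit theorem for Markov chains with normal transition operators,
started at a point.
\textit{Probab. Theory Related Fields} \textbf{119}, 508--528.

\bibitem{DNS}
J.-D.~Deuschel, T.A.~Nguyen and M.~Slowik (2018).
Quenched invariance principles for the random conductance model on a random
graph with degenerate ergodic weights.
\textit{Probab. Theory Related Fields} \textbf{170}, 363--386.

\bibitem{Faggionato}
A.~Faggionato (2008).
Random walks and exclusion processes among random conductances on random
infinite clusters: homogenization and hydrodynamic limit.
\textit{Electron. J. Probab.} \textbf{13}, 2217--2247.

\bibitem{Grimmett}
G.R.~Grimmett (1999). \textit{Percolation}, second edition. Springer, Berlin.

\bibitem{JS}
J.~Jacod and A.N.~Shiryaev (2003).
\textit{Limit Theorems for Stochastic Processes}, second edition.
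Springer, Berlin.

\bibitem{KV}
C.~Kipnis and S.R.S.~Varadhan (1986).
Central limit theorem for additive functionals of reversible Markov processes
and applications to simple exclusions.
\textit{Commun. Math. Phys.} \textbf{104}, 1--19.

\bibitem{Krengel}
U.~Krengel (1985). \textit{Ergodic Theorems}. De Gruyter, Berlin.

\bibitem{LZ}
T.J.~Lyons and W.~Zheng (1988).
A crossing estimate for the canonical process on a Dirichlet space and a
tightness result. \textit{Ast\'erisque} \textbf{157--158}, 249--271.

\bibitem{Mathieu}
P.~Mathieu (2008).
Quenched invariance principles for random walks with random conductances.
\textit{J. Statist. Phys.} \textbf{130}, 1025--1046.

\bibitem{MP}
P.~Mathieu and A.L.~Piatnitski (2007).
Quenched invariance principles for random walks on percolation clusters.
\textit{Proc. R. Soc. A} \textbf{463}, 2287--2307.

\bibitem{MW}
M.~Maxwell and M.~Woodroofe (2000).
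Central limit theorems for additive functionals of Markov chains.
\textit{Ann. Probab.} \textbf{28}, 713--724.

\bibitem{SS}
V.~Sidoravicius and A.-S.~Sznitman (2004).
Quenched invariance principles for walks on clusters of percolation or among
random conductances.
\textit{Probab. Theory Related Fields} \textbf{129}, 219--244.

\bibitem{Wu}
L.~Wu (1999).
Forward-backward martingale decomposition and compactness results for additive
functionals of stationary ergodic Markov processes.
\textit{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{35}, 121--141.

\end{thebibliography}

\end{document}
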